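\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newtheorem{corollary}{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bV}{\mathbb V}
\newcommand{\bA}{\mathbb A}
\newcommand{\kb}{\bar k}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\begin{document}
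\title[Purely inseparable resolution]{Purely inseparable resolution of singularities after adjoining indeterminates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a variety over a field $k$ of characteristic $p>0$. We prove that $X$ has a regular purely inseparable alteration once finitely many indeterminates are adjoined to $k$. It follows that the conjecture of Abramovich and Oort holds in all dimensions over every field with $[k:k^p]=\infty$.
\end{abstract}

\maketitle

\section{Introduction}

In what follows, a variety is an integral separated scheme of finite type over a field of characteristic $p>0$. Our starting point is the link between Buchsbaum theory and blowing up. In a generalized Cohen--Macaulay local ring $R$, the difference $\ell(R/\fq)-e(\fq)$ is bounded as $\fq$ runs over the parameter ideals, and blowing up a standard parameter ideal gives a Cohen--Macaulay scheme. This circle of ideas led to the Macaulayfication theorems of \cite{Fa,Kaw,Ce}; see \cite{Mac} for a recent normal version.

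Quy \cite{Q} and Ma and Quy \cite{MQ} developed a Buchsbaum theory for tight closure, in which the defect of $R$ is measured by $\fq^*/\fq$. It is natural to ask whether this defect can also be removed by blowing up. Purely inseparable extensions already account for the part $\fq^F/\fq$ coming from Frobenius closure. If we allow them, the strongest form of the question is the following problem of Abramovich and Oort \cite[2.9]{AO}, stated as in \cite[Conjecture 1.3.1]{Te13}.

\begin{conjecture}
For every variety $X$ there is an alteration $Y\to X$ such that $Y$ is regular and $k(Y)/k(X)$ is purely inseparable.
\end{conjecture}

In dimension at most three this follows from resolution of singularities \cite{CP}. In higher dimensions, de Jong \cite{dJ96,dJ97} found regular alterations that are Galois up to a purely inseparable extension. Gabber \cite[Expos\'e X]{ILO} made the degree prime to a given $\ell\ne p$, and Temkin \cite{Te17} made it a power of $p$. Temkin \cite{Te13} also proved the conjecture locally along each valuation, with a field extension depending on the valuation. Our result is global, at the price of some parameters.

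\begin{maintheorem}
Let $X$ be a variety over a perfect field $k$ of characteristic $p>0$, and let $Z\subsetneq X$ be closed. There are a projective birational morphism $X'\to X$ with $X'$ normal, a dense open subset $T$ of an affine space $\bA^N_k$, and a finite universal homeomorphism
$$W\longrightarrow X'\times_k T$$
such that $W$ is smooth and the reduced preimage of $Z$ is a simple normal crossing divisor. Keeping $X'$ fixed, one can make the codimension of $\bA^N_k\setminus T$ arbitrarily large.
\end{maintheorem}

\begin{corollary}\label{AO}
Let $X$ be a variety over any field $k$ of characteristic $p>0$, and let $Z\subsetneq X$ be closed.
\begin{enumerate}
\item For some $N$, the conjecture holds for $X\otimes_k k(t_1,\ldots,t_N)$.
\item If $[k:k^p]=\infty$, the conjecture holds for $X$.
\end{enumerate}
In both cases the alteration is projective and the reduced preimage of $Z$ is a simple normal crossing divisor.
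\end{corollary}

For tight closure the parameters cause no loss.

\begin{corollary}\label{tight}
For $X'$ as in the Main Theorem there is $q=p^e$ such that $(I^*)^{[q]}=I^{[q]}$ for every ideal $I$ of every local ring of $X'$. In particular $I^*=I^F$.
\end{corollary}

We do not prove the conjecture itself over perfect fields. The general fibre of $W\to T$ need not be smooth, although the generic fibre is regular.

The proof has two parts. First we find a Galois alteration $Y\to X$ on which the fixed locus of every element of the group $G$, tame or wild, is a union of boundary strata. The quotient $Y/G$ can still have wild singularities. We then build a bundle over $Y$ whose fibres are fixed pointwise by the stabilizers, but in which nearby points are moved much further along the fibres than along $Y$. Its quotient is smooth outside a set of large codimension, and is homeomorphic to a vector bundle over $Y/G$. The parameters are the sections of that vector bundle.

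Several ideas are borrowed. The induction by curve fibrations is de Jong's. The plan of making the Galois action toroidal is due to Abramovich and de Jong \cite{AdJ}, whose quotient step requires $p\nmid|G|$. Closing a set of polynomials under derivatives is the device behind Thom's lemma, and our use of Hasse derivatives on discs is related to \cite{Te17b}. The degeneration of a group of order $p$ along a divisor goes back to \cite{TO}, and the description of sheaves by filtrations to \cite{Kl}. Borger \cite{Bo} adjoined roots of generic elements to simplify the ramification of discrete valuation rings. Removing a subset of large codimension from a representation is Totaro's construction \cite{To}.

Section 2 gathers what we need about toroidal actions and nodal curves. The alteration is constructed in Section 3. The Main Theorem and its corollaries are proved in Section 4, and Section 5 lists some questions.

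\section{Preliminary}

Except in the proof of Corollary \ref{AO}, the field $k$ is perfect. A \emph{point} of $Y$ is a $\kb$-valued point, and $\cO_{Y,y}$ is the strictly henselian local ring. If a finite group $G$ acts on $Y$ over $k$, the stabilizer $G_y$ acts on $\cO_{Y,y}$ and trivially on its residue field. Boundary components and strata are those of $Y_{\kb}$.

\subsection{Toroidal actions}
A normal variety $Y$ with a reduced divisor $D$ is \emph{toroidal} if it is \'etale locally a toric variety with its boundary. Let $M_y$ be the group of Cartier divisors on $\Spec\cO_{Y,y}$ supported on $D$, written multiplicatively, and let $M_y^+$ be the monoid of effective ones. Their equations, determined up to units, are called \emph{monomials}. A \emph{toroidal modification} is the normalized blow-up of an ideal sheaf locally generated by monomials.

\begin{remark}\label{toroidal}
We use the following standard facts.
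\begin{enumerate}
\item If equations for the elements of $M_y$ are chosen multiplicatively, and $s_1,\ldots,s_l$ restrict to regular parameters on the stratum through $y$, then $\widehat\cO_{Y,y}=\kb[[M_y^+]][[s_1,\ldots,s_l]]$ (\cite[Theorem 3.2]{Kat}).
\item Let $y'$ lie over $y$ in a toroidal modification. Then $M_y\to M_{y'}$ is surjective. Locally, the stratum of $y'$ is a torus bundle over that of $y$, and the character group of the torus is the kernel of this map.
\item A projective toroidal variety with an action of $G$ preserving $D$ has an equivariant toroidal modification that is smooth with simple normal crossing boundary (\cite[Expos\'e VIII, \S3.4]{ILO}).
\item A conical polyhedral complex with an integral structure has a projective subdivision into regular cones (\cite[Chapter II, \S2]{KKMS}).
\end{enumerate}
\end{remark}

\begin{definition}
An action of $G$ on $(Y,D)$ is \emph{toroidal} if, for every point $y$, the group $G_y$ preserves each branch of $D$ at $y$ and acts trivially on the stratum through $y$.
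\end{definition}

For such an action, every fixed locus is a union of strata. If $\sigma\in G_y$ and $m$ is a monomial, then $\sigma(m)/m$ is a unit. Its restriction to the stratum is multiplicative in $\sigma$, so it is a constant root of unity $\chi_m(\sigma)$. We put
$$P_y=\bigcap_{m\in M_y}\ker\chi_m,\qquad M_y^0=\{m\in M_y\mid\chi_m=1\}.$$
The finite abelian groups $G_y/P_y$ and $M_y/M_y^0$ are dual to each other and have order prime to $p$.

\begin{lemma}\label{stabilizers}
Let $G$ act toroidally on $Y$.
\begin{enumerate}
\item Let $\sigma\in G_y$ have order prime to $p$, and let $S$ be a stratum of $\Spec\cO_{Y,y}$. Then $\sigma$ acts trivially on $S$ if and only if $\chi_m(\sigma)=1$ for all $m\in M_y^+$ not vanishing on $S$. In particular, $P_y$ is a $p$-group if the action is faithful.
\item The action on an equivariant toroidal modification is toroidal. If $y'$ lies over $y$, then $G_{y'}$ consists of the $\sigma\in G_y$ with $\chi_m(\sigma)=1$ for all $m\in\ker(M_y\to M_{y'})$. In particular $P_{y'}=P_y$.
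\end{enumerate}
\end{lemma}
\begin{proof}
(1) Necessity is clear. The cotangent space of $\overline S$ at $y$ is an extension of that of the closed stratum by a space spanned by the monomials in question. If their characters are trivial on $\sigma$, then $\sigma$, being semisimple, is trivial on this cotangent space and hence on $\overline S$.

(2) An element $\sigma\in G_y$ preserves the divisor of each monomial, so it preserves every stratum above $y$. On the torus bundle of Remark \ref{toroidal}(2), it is trivial on the base and multiplies the coordinate $m$ by $\chi_m(\sigma)$.
\end{proof}

\begin{definition}
A faithful toroidal action is \emph{adapted} if the following hold.
\begin{enumerate}
\item[(a)] The components of $D$ are normal, and two distinct components that meet are not conjugate under $G\times\Gal(\kb/k)$.
\item[(b)] If $D_1,\ldots,D_r$ are the components through a point $y$, then $M_y^0$ has a basis $x_1,\ldots,x_r\in M_y^+$ such that $x_a$ vanishes only along $D_a$.
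\end{enumerate}
\end{definition}

\begin{lemma}\label{adapted}
Let $G$ act faithfully and toroidally on a projective variety $Y$, and let $\mathfrak a$ be a nonzero $G$-stable monomial ideal sheaf. There is an equivariant toroidal modification on which $\mathfrak a$ becomes invertible and the action is adapted. In {\rm(b)}, the order of $x_a$ along $D_a$ is the prime-to-$p$ part of the order of the inertia group of $D_a$.
\end{lemma}
\begin{proof}
After blowing up $\mathfrak a$, resolving, and subdividing barycentrically, we may assume that $\mathfrak a$ is invertible and (a) holds. The quotient of the cone complex by $G\times\Gal(\kb/k)$ is then a conical polyhedral complex.

Let $y_1$ be either a point of a stratum whose closure contains $y$, or a point above $y$ in an equivariant toroidal modification. By Lemma \ref{stabilizers}, the image of $G_{y_1}$ in $G_y/P_y$ is the annihilator of $\ker(M_y\to M_{y_1})$. By duality, $M^0_{y_1}$ is the image of $M^0_y$. So the lattices $M^0$ define an integral structure on the quotient complex, compatible with subdivisions. Now apply Remark \ref{toroidal}(4). The last assertion follows by taking $y_1$ general on $D_a$.
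\end{proof}

\subsection{Nodal curves}
Let $G$ act on a projective variety $X$. A \emph{Galois alteration} $(X_1,G_1)\to(X,G)$ consists of a surjection $G_1\to G$ of finite groups and an equivariant alteration $X_1\to X$ of projective varieties, such that the invariants in $k(X_1)$ of the kernel of $G_1\to G$ are purely inseparable over $k(X)$. A composite of Galois alterations is a Galois alteration. A \emph{special point} of a marked nodal curve is a marked point or a branch of a node.

\begin{theorem}[de Jong, Temkin]\label{stable}
Let $X\to B$ be a dominant $G$-equivariant morphism of projective varieties whose generic fibre is a smooth geometrically connected curve. Let $\Sigma$ be a finite $G$-stable set of closed points of that curve. There are a Galois alteration $(B_1,G_1)\to(B,G)$, a $G_1$-equivariant projective marked nodal curve $C\to B_1$, and an equivariant morphism $C\to X\times_BB_1$ that is an isomorphism on generic fibres and identifies the marked points with the points over $\Sigma$. If $X\to B$ is a nodal curve, every contracted component of a geometric fibre of $C$ has at least three special points.
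\end{theorem}

This is the stable modification theorem \cite[Theorems 1.1, 1.2 and 1.5]{Te10}, applied after splitting $\Sigma$ and flattening. One takes for $B_1$ a sufficiently high normal equivariant model of a finite normal extension of $k(B)^G$. The action lifts to $C$ because the stable modification over a normal base is unique.

\begin{remark}\label{analytic}
Let $\Omega$ be a complete algebraically closed nonarchimedean field with residue field $\kb$. For a nodal model over $\cO_\Omega$ of a smooth projective curve, we use the following facts (\cite{BL,BPR}).
\begin{enumerate}
\item Each component $\Theta$ of the special fibre defines a point $\xi_\Theta$ of the analytic curve. A rational function $g\neq0$ has a reduction $g_\Theta\in\kb(\Theta)^\times$, defined up to a scalar.
\item The residue class of a smooth point $c\in\Theta$ is an open unit disc. If $z$ is a coordinate on it, reduction identifies $\kb[[z]]$ with $\widehat\cO_{\Theta,c}$. The residue class of a node $xy=\varpi$ is the annulus $|\varpi|<|x|<1$.
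\item If the direction from $\xi_\Theta$ corresponding to a point $c$ of $\Theta$ is an open disc, then $\ord_c g_\Theta$ is the number of zeros minus the number of poles of $g$ in that disc.
\item Give the edge of a node $xy=\varpi$ the length $-\log|\varpi|$. The dual graph of a dominating nodal model is obtained by subdividing edges and attaching trees.
\end{enumerate}
\end{remark}

\section{Alterations with a toroidal action}

\begin{theorem}\label{alteration}
Let a finite group $G$ act on a projective variety $X$, and let $Z\subsetneq X$ be closed. There are a Galois alteration $(Y,G')\to(X,G)$ with $Y$ smooth, and a simple normal crossing divisor $D$ containing the preimage of $Z$, such that $G'$ acts toroidally on $(Y,D)$.
\end{theorem}

\begin{proof}
We use induction on $d=\dim X$. The case $d=0$ is trivial.

\medskip\noindent\textbf{Step 1: a curve fibration.}
Put $K=k(X)$ and choose a transcendence basis $v_1,\ldots,v_{d-1},u$ of $K^G$ over $k$. Let $F_0=k(v_1,\ldots,v_{d-1})$, and let $F$ be the algebraic closure of $F_0$ in $K$. After replacing $F$ and $K$ by $F^{1/p^e}$ and $KF^{1/p^e}$ for large $e$, the field $K$ is the function field of a smooth geometrically connected projective curve $\mathbf C$ over $F$.

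Choose normal equivariant projective models $X_0\to B_0$ of $K/F$ such that $X_0$ maps to $X$ and $u$ is a morphism $X_0\to\mathbb P^1$. Theorem \ref{stable} gives an equivariant nodal curve $C_1\to B_1$ mapping to $X_0$.

\medskip\noindent\textbf{Step 2: the marked points.}
Cover $C_1$ by finitely many \'etale charts $U_\alpha$. Over an \'etale neighbourhood in $B_1$, each chart is \'etale either over an affine line with coordinate $x_\alpha$, or over a curve $x_\alpha y_\alpha=\varpi_\alpha$. In both cases $x_\alpha$ is an \'etale coordinate on the generic fibre. Let $\partial_\alpha^{(n)}$ denote the Hasse derivatives with respect to it.

Choose a finite set $\Sigma_0$ of closed points of $\mathbf C$ containing:
\begin{enumerate}
\item[(i)] the points that map into $Z$;
\item[(ii)] the images of the isolated zeros of $\partial_\alpha^{(n)}u$, for $1\le n\le\deg u$;
\item[(iii)] the images of the zeros of $x_\alpha-y_\alpha$ in the nodal charts;
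\item[(iv)] the generic points of finitely many \'etale local sections of $C_1\to B_1$, which together meet every component of every geometric fibre in at least three smooth points.
\end{enumerate}
For (iv), note that sections with this property for one fibre have it for the nearby fibres.

Let $f_0\in F_0[U]$ be a nonzero polynomial vanishing at all finite values of $u$ on $\Sigma_0$. Let $\cF$ consist of $1$, $U$, $f_0$ and the nonzero Hasse derivatives of $f_0$. Up to scalars, $\cF\cup\{0\}$ is closed under Hasse derivatives. The functions $f(u)$, for $f\in\cF$, are $G$-invariant. Let $\Sigma$ be the set of their zeros and poles. It is $G$-stable and contains $\Sigma_0$.

Apply Theorem \ref{stable} to $C_1$ and $\Sigma$ to get a marked nodal curve $C_2\to B_2$. By (iv), its fibres are stable pointed curves.

\medskip\noindent\textbf{Step 3: the base.}
Outside a proper closed subset of $B_2$, both curves are smooth and the preimage of $Z$ lies in the marked sections. Apply the inductive hypothesis to $B_2$ and this subset. We obtain a smooth variety $B$ with a toroidal action of a group $G'$.

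Let $C\to C'$ be the pullback of $C_2\to C_1$ to $B$. At a node $xy=\varpi$ of either curve, $\varpi$ is a monomial on $B$. Hence $C$ is toroidal, with boundary the union of the marked sections and the preimage of the boundary of $B$. Also $(C,G')\to(X,G)$ is a Galois alteration. By Remark \ref{toroidal}(3) and Lemma \ref{stabilizers}(2), it remains to show that the action on $C$ is toroidal.

Fix a point $b$ of $B$ and $\sigma\in G'_b$. Embed $\cO_{B,b}$ in $\kb[[t]]$ by sending regular parameters to algebraically independent series without constant term. Let $\Omega$ be the completed algebraic closure of $\kb((t))$, and apply Remark \ref{analytic} to the resulting models of $\mathbf C_\Omega$.

\medskip\noindent\textbf{Claim 1.} \emph{The element $\sigma$ does not interchange the two branches at a node of $C_b$.}

Let $\Gamma\supset\Gamma'$ be the metric dual graphs of $C_b$ and $C'_b$. Since $\sigma$ preserves the divisor of each monomial at $b$, it acts on them by isometries. By (iii), the annulus of each edge of $\Gamma'$ contains a marked point with $|x|=|y|$. So the midpoint of that edge is a vertex of $\Gamma$.

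Suppose $\sigma$ reverses an edge of $\Gamma$. That edge is not in an attached tree, because $\sigma$ preserves the distance to $\Gamma'$. So it lies in an edge of $\Gamma'$, which is also reversed. The two edges then have the same midpoint, and this point is a vertex of $\Gamma$, a contradiction.

\medskip\noindent\textbf{Claim 2.} \emph{For each component $\Theta$ of $C_b$, some $f(u)_\Theta$ with $f\in\cF$ is nonconstant.}

Some direction from $\xi_\Theta$ is an open disc $O$ that contains a marked point and lies in a residue class of $C'$. If $\Theta$ is not contracted in $C'$, this follows from (iv). If it is contracted, it lies in a tree of rational curves that meets the rest of $C_b$ in at most two points. Then one of its three or more special points is marked, or leads to a subtree attached only there, and such a subtree carries a marked point.

Since $u$ is a morphism on $C'$, the disc $O$ cannot contain both a zero and a pole of $u$. If it contains a pole, $u_\Theta$ has a pole by Remark \ref{analytic}(3). Otherwise the marked point in $O$ is a zero of some $f(u)$, and $f(u)_\Theta$ has a zero.

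\medskip\noindent\textbf{Claim 3.} \emph{If $\sigma$ fixes a smooth unmarked point $c\in\Theta$, then $\sigma$ is trivial on $\Theta$.}

The residue disc $O$ of $c$ contains no point of $\Sigma$ and lies in a residue class of $C'$. On that class some $x_\alpha$ is an open immersion into the affine line. So $O$ has a coordinate $z=(x_\alpha-a)/\rho$ with $a,\rho\in\Omega$.

Write $u=u_0+\lambda w$ with $u_0,\lambda\in\Omega$, where $w=\sum_{n\ge1}w_nz^n$ and $\max|w_n|=1$. Let $\bar w\in\kb[[z]]$ be the reduction of $w$, and let $e$ be its order. Then $e\le\deg u$. For $1\le n<e$, condition (ii) shows that $\partial_z^{(n)}w$ is identically zero or has no zero on $O$. Its absolute value is therefore the constant $|w_n|<1$, and so $\partial_z^{(n)}\bar w=0$.

If $p^j$ is maximal with $\bar w\in\kb[[z^{p^j}]]$, then $\partial_z^{(p^j)}\bar w\ne0$. Hence $e\le p^j$, and so $e=p^j$. Thus $\bar w$ is the $p^j$-th power of a local parameter at $c$.

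By Claim 2, choose $f\in\cF$ of least degree with $f(u)_\Theta$ nonconstant. Let $\varphi\in\kb[U]$ be the reduction of $f(u_0+\lambda U)$, scaled to have Gauss norm one. Then $f(u)_\Theta=\varphi(\bar w)$. For $n\ge1$, the $n$-th Hasse derivative of $\varphi$ is zero or gives the reduction of the $n$-th Hasse derivative of $f$. By minimality it is constant. So $\varphi-\varphi(0)$ is a nonzero additive polynomial, and
\begin{equation}\label{shape}
f(u)_\Theta=\beta+s^{p^{i}}
\end{equation}
for a constant $\beta$, an integer $i\ge0$ and a local parameter $s$ at $c$.

The horizontal part of the divisor of $f(u)$ is marked. So $f(u)=hg$ near $c$, where $h$ is in the fraction field of $\cO_{B,b}$ and $g$ is a unit. The restriction $g|_\Theta$ is the reduction of $f(u)$. Since $f(u)$ is invariant, $\sigma(g)/g=h/\sigma(h)$ is a unit pulled back from the base. It is therefore constant on $\Theta$, and the constant is $1$ because $\sigma$ fixes $c$. By \eqref{shape}, $\sigma$ fixes $s$. This proves Claim 3.

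\medskip\noindent\textbf{Step 4: conclusion.}
Let $\sigma$ fix $c\in C_b$. It acts trivially on the stratum $S$ through $b$. By Claim 1 it preserves every boundary branch at $c$. If $c$ is a node or a marked point, the stratum through $c$ is \'etale over $S$, so $\sigma$ is trivial on it.

Otherwise the stratum through $c$ is open in $C\times_BS$. Every node of $C_b$ persists along $S$, because its parameter is a monomial vanishing at $b$. Hence, \'etale locally on $S$, the normalization of $C\times_BS$ is a disjoint union of families of smooth stable pointed curves. By Claim 3, $\sigma$ is trivial on the fibre over $b$ of the family through $c$. The automorphism scheme of a stable pointed curve is unramified over the base \cite{Kn}. So $\sigma$ is trivial on that family, and the action on $C$ is toroidal.
\end{proof}

\section{Proof of the main theorem}

For a group $P$ and a ring $A$, let $\Map(P,A)$ be the $A$-algebra of all functions $P\to A$. We will twice use the following observation.

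\begin{remark}\label{free}
Suppose a module is generated by finitely many elements $m_lv_l$, where the $v_l$ are vectors in a $\kb$-vector space and the $m_l$ are monomials with $m_1\mid m_2\mid\cdots$. Then it is free. A basis is obtained by discarding each $m_lv_l$ for which $v_l$ is in the span of the earlier vectors.
\end{remark}

The next proposition builds the bundle. Put $V=\kb[G]$, with the left regular action.

\begin{proposition}\label{bundle}
Let $G$ act faithfully and toroidally on a smooth projective variety $Y_0$ with simple normal crossing boundary. There are an equivariant toroidal modification $Y$ with adapted action, a $G$-stable locally free sheaf $E\subset k(Y)\otimes_kk[G]$ of rank $|G|$, and an integer $c$, with the following properties at every point $y$. Here $P=P_y$ and $A=\kb[M_y^+]$.
\begin{enumerate}
\item $G_y$ acts trivially on the fibre of $E$ at $y$.
\item $E_y$ has a basis $m_i\otimes v_i$, where $m_i\in M_y$ and the $v_i$ form a basis of $V$. Write $\sigma v_i=\sum_j\rho_{ij}(\sigma)v_j$. The functions
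$$a_{ij}(\sigma)=\rho_{ij}(\sigma)\,m_i/m_j\qquad(\sigma\in P)$$
take values in $A$. The subalgebra $\Lambda\subset\Map(P,A)$ that they generate has an $A$-basis consisting of monomials times linearly independent $\kb$-valued functions.
\item There are normal subgroups $1=P_0\subset P_1\subset\cdots\subset P_r=P$ and monomials $g_1,\ldots,g_r\in M_y^+$ such that
$$g_a\Map(P/P_{a-1},A)\subset\Lambda.$$
Moreover, $P_a$ fixes the zero set of $g_a$ pointwise, and $g_a$ has order at most $c$ along each boundary component.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{A first modification.}
For $\sigma\ne1$ of $p$-power order, the radical ideal $\mathfrak r_\sigma$ of its fixed locus is monomial. Apply Lemma \ref{adapted} to the product of all $\mathfrak r_\sigma+\mathfrak r_\tau$, and call the result $Y_1$. By Lemma \ref{stabilizers}(2), the fixed loci of these elements on $Y_1$ are divisors, and near each point they are totally ordered by inclusion.

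For a boundary component $D_a$ of $Y_1$, let $I_a$ be its inertia group and $P_a$ the Sylow $p$-subgroup of $I_a$. The group $I_a/P_a$ is cyclic of some order $e_a$, and the character $\chi_a$ of a uniformizer is faithful on it. At a point $y_1$ we can number the components through $y_1$ so that
$$P_1\subset P_2\subset\cdots\subset P_r=P_{y_1}.$$
The groups $I_a$ and $P_a$ are normal in $G_{y_1}$.

\medskip\noindent\textbf{The sheaf.}
Let $\fn_a\subset\kb[I_a]$ be the nilpotent ideal generated by the $\sigma-1$ with $\sigma\in P_a$. Define an increasing filtration $F_a$ of $V$ as follows. Put $F_a(n)=V$ for $n\ge e_a$. For $n=-je_a+i$ with $j\ge0$ and $0\le i<e_a$, let $F_a(n)$ be the preimage in $\fn_a^jV$ of the sum of the eigenspaces of $1,\chi_a^{-1},\ldots,\chi_a^{-i}$ in $\fn_a^jV/\fn_a^{j+1}V$. Then:
\begin{itemize}
\item $I_a$ acts on $F_a(n)/F_a(n-1)$ through $\chi_a^{-n}$;
\item $F_a(-1)=\fn_aV$, and $F_a(n)=0$ for $n<-|G|^2$.
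\end{itemize}

Let $E_1$ be the sheaf of rational $V$-valued functions that are regular off the boundary and lie in $\sum_n\pi_a^n\cO\otimes F_a(n)$ at the generic point of each $D_a$, where $\pi_a$ is a uniformizer. The construction commutes with $G$ and with $\Gal(\kb/k)$. So $E_1$ is $G$-stable and defined over $k$. Computing in a toric chart, where everything is graded by monomials, we see that its stalk at $y_1$ is generated by the elements
$$m\otimes v\quad\text{with}\quad m\in M_{y_1},\quad v\in\bigcap_{a=1}^rF_a(\ord_{D_a}m).$$

Choose a complement $\mu$ to $P_{y_1}$ in $G_{y_1}$. Then $\mu\cap I_a$ maps onto $I_a/P_a$, and all the filtrations are $G_{y_1}$-stable. Let $v$ be a $\mu$-eigenvector with character $\zeta$, and let $n_a(v)$ be the least $n$ with $v\in F_a(n)$. The restriction of $\zeta$ to $\mu\cap I_a$ is $\chi_a^{-n_a(v)}$. So a monomial with character $\zeta^{-1}$ has order congruent to $n_a(v)$ modulo $e_a$ along $D_a$. Multiplying it by powers of the adapted basis $x_1,\ldots,x_r$, we obtain a monomial $m(v)$ with
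$$\chi_{m(v)}=\zeta^{-1},\qquad\ord_{D_a}m(v)=n_a(v)\quad(1\le a\le r).$$

The elements $m(v)\otimes v$ generate the stalk, and their classes in the fibre are fixed by $\mu$. Let $\sigma\in P_{y_1}=P_r$. Every $\mu$-eigencomponent $v'$ of $\sigma v-v$ satisfies $n_a(v')\le n_a(v)$ for all $a$, and $n_r(v')<n_r(v)$. So $m(v')$ properly divides $m(v)$, and $m(v)\otimes v'$ vanishes in the fibre. Hence $G_{y_1}$ acts trivially on the fibre of $E_1$.

\medskip\noindent\textbf{A second modification.}
By Lemma \ref{adapted}, choose an adapted $Y\to Y_1$ with the following property: any two monomials on $Y_1$ whose orders along the boundary components are at most $2|G|^5$ in absolute value become comparable for divisibility at each point of $Y$. This only requires finitely many ideals to become invertible. Indeed, the $|G|$-th power of such a monomial is locally the equation of one of finitely many invariant Cartier divisors.

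Put $E=\cO_YE_1$, and let $y$ lie over $y_1$, so that $P=P_{y_1}$. The fibre of $E$ at $y$ is a quotient of that of $E_1$ at $y_1$, which gives (1).

By Remark \ref{free}, $E_y$ has a basis $m_i\otimes v_i$ chosen among the $m(v)\otimes v$. The linear operator $1\otimes\sigma$ preserves $E_y$, so $a_{ij}(\sigma)\in A$. Each $a_{ij}$ satisfies a monic equation of degree $|P|$ over $A$. Hence $\Lambda$ is spanned by products of at most $|G|^3$ of the $a_{ij}$. Each product is a $\kb$-valued function times a monomial within the above bound. So Remark \ref{free} gives (2).

\medskip\noindent\textbf{Proof of (3).}
Fix $a$. Let $H$ be the subgroup generated by $I_1,\ldots,I_{a-1}$, and put $\mu'=\mu\cap H$. Then $H$ is normal in $G_{y_1}$. The group $H/P_{a-1}$ is generated by normal subgroups of order prime to $p$, so $H\cap P=P_{a-1}$.

Given $\varphi:P/P_{a-1}\to\kb$, define a linear form $\lambda$ on $V$ by $\lambda([h\sigma])=\varphi(\sigma)$ for $h\in H$ and $\sigma\in P$, and by zero on the other basis elements. Put $v=|\mu'|^{-1}\sum_{\gamma\in\mu'}[\gamma]$. Then
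$$\lambda(\sigma v)=\varphi(\sigma)\qquad(\sigma\in P).$$
For $b<a$ we have $v\in F_b(0)$, since $\mu\cap I_b$ fixes $v$. We also have $\lambda(F_b(-1))=0$, since $\lambda$ is $P_b$-invariant. Thus, for $g=(x_a\cdots x_r)^{|G|^2}$, the element $g\otimes v$ lies in $E_y$ and $g\lambda$ maps $E_y$ into $\cO_{Y,y}$.

Write $v=\sum c_iv_i$. The elements $c_ig/m_i$ and $\lambda(v_j)gm_j$ then lie in $A$, and
$$g^2\varphi=\sum_{i,j}(c_ig/m_i)\,(\lambda(v_j)gm_j)\,a_{ij}\in\Lambda.$$
Take $g_a=g^2$. Its zero set is the preimage of $D_a\cup\cdots\cup D_r$, which $P_a$ fixes pointwise by Lemma \ref{stabilizers}(2). Its orders on $Y_1$ are bounded independently of the point, and hence so are its orders on $Y$.
\end{proof}

Keep this notation, and let $\pi:Y\to\bar X=Y/G$ be the quotient. Let $\Delta_1,\ldots,\Delta_s$ be the invariant Cartier divisors supported on the orbits of boundary components under $G\times\Gal(\kb/k)$ whose local equations form the adapted bases. For $n\ge|G|$ put
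$$\cE_0=\bigl(E\oplus\cO(\Delta_1)\oplus\cdots\oplus\cO(\Delta_s)\bigr)^{\oplus n}.$$
All stabilizers act trivially on the fibres of $\cE_0$. Fix a power $q\ge c$ of $p$ and a Cartier divisor $H$ on $\bar X$, and put
$$\cE=\cE_0\otimes\pi^*\cO(-qH),\qquad\bV=\Spec\Sym\cE.$$

The sheaf $\cE$ is a lattice in $k(Y)\otimes_kU$, where $U=(k[G]\oplus k^s)^{\oplus n}$. So the function field of $\bV$ is $k(Y)(U)$. Let $\widetilde\bV$ be the normalization of $\bV$ in $k(Y)(U^{1/q})$. The group $G$ acts on $\widetilde\bV$.

Let $\bV^\circ\subset\bV$ be the open set where the $n$ components in $E^\vee$ span the fibre and where, for each $j$, some component in $\cO(\Delta_j)^\vee$ is nonzero. Its complement has codimension at least $n-|G|+1$ in each fibre. Write $\widetilde\bV^\circ$ for the preimage of $\bV^\circ$.

\begin{proposition}\label{smooth}
The quotient $\widetilde\bV^\circ/G$ is smooth, and the reduced preimage in it of the boundary of $\bar X$ is a simple normal crossing divisor.
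\end{proposition}

\begin{proof}
Let $\xi$ be a point of $\widetilde\bV^\circ$ over $y\in Y$, and let $R$ be its complete local ring. The stabilizer of $\xi$ is $G_y$, so we must compute $R^{G_y}$.

\medskip\noindent\textbf{Coordinates.}
Let $\gamma\in k(\bar X)$ be a local equation of $H$. Number the $\Delta_j$ so that those through $y$ are $\Delta_1,\ldots,\Delta_\ell$. Let $x_j$ be a local equation of $\Delta_j$, with $x_j=1$ for $j>\ell$. For $1\le l\le n$, let $z_{jl}$ be the basis vectors of the trivial summands of $U$, and let $v_{il}$ be the copies of $v_i$.

The functions $u_{jl}=\gamma^qz_{jl}/x_j$ are among the fibre coordinates of $\bV$. After renumbering for each $j$, we may assume that all $u_{j1}$ are units at $\xi$. Then
$$\tilde x_j=x_ju_{j1}=\gamma^qz_{j1}\qquad(j\le\ell)$$
are \emph{invariant} equations for the basis of $M_y^0$. The index of $M_y^0$ in $M_y$ is prime to $p$. So Hensel's lemma extends this to a multiplicative choice $m\mapsto\tilde m$ of equations for all $m\in M_y$. A prime-to-$p$ power of $\tilde m$ is invariant, and therefore $\sigma\tilde m=\chi_m(\sigma)\tilde m$ for $\sigma\in G_y$.

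Put $w_{il}=\gamma^q\tilde m_iv_{il}$. The following functions restrict to \'etale coordinates on the stratum of $\bV$:
\begin{enumerate}
\item[(I)] lifts to $\cO_{Y,y}$ of parameters on the stratum of $y$, and the $u_{j1}$ for $j\le\ell$;
\item[(II)] the $u_{j1}$ for $j>\ell$, the ratios $z_{jl}/z_{j1}$ for $l\ge2$, and the $w_{il}$.
\end{enumerate}
Locally, adjoining $U^{1/q}$ is the same as adjoining the $q$-th roots of all the $\tilde m$ and of the functions (II). Here we again use that $[M_y:M_y^0]$ is prime to $p$.

Let $\psi:A\to R$ be the ring homomorphism with $\psi(\beta m)=(\beta\tilde m)^{1/q}$ for $\beta\in\kb$. Let $A'\subset R$ be the closure of its image, with maximal ideal $\fm'$. By Remark \ref{toroidal}(1), $R$ is a power series ring over $A'$. Its variables are the functions (I) and the $q$-th roots of the functions (II), each minus its value at $\xi$.

\medskip\noindent\textbf{The wild quotient.}
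For $f\in R$, define its orbit function $\mathrm o(f)\in\Map(P,R)$ by $\mathrm o(f)(\sigma)=\sigma f$. Let $\Lambda_R\subset\Map(P,R)$ be the $R$-span of $\psi(\Lambda)$. It is a subalgebra, and it is free over $R$ by Proposition \ref{bundle}(2). We claim that $\Lambda_R$ is the $R$-span of all orbit functions.

The group $P$ fixes $A'$ and all the functions (II) except the $w_{il}$. For these we have
$$\sigma(w_{il}^{1/q})=\sum_j\psi(a_{ij}(\sigma))\,w_{jl}^{1/q}.$$
The matrix $(w_{jl}^{1/q})$ has rank $|G|$ at $\xi$. So the $\mathrm o(w_{il}^{1/q})$ span the same $R$-module as the $\psi(a_{ij})$, and they generate the algebra $\Lambda_R$.

Next let $f$ be a function in (I), and let $\tau\in P_a$. If $f\in\cO_{Y,y}$, then $\tau f-f$ vanishes on the zero set of $g_a$. If $f=u_{j1}$, the same holds for $\tau(f)/f-1=x_j/\tau(x_j)-1$, because $\tau$ has $p$-power order. An element of $\cO_{Y,y}$ vanishing on that set has $q$-th power divisible by $g_a$, since $q\ge c$ and $Y$ is normal. As $R$ is normal too, we obtain
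\begin{equation}\label{small}
\sigma\tau f-\sigma f\in\psi(g_a)R\qquad(\sigma\in P,\ \tau\in P_a).
\end{equation}
Choose maps $\theta_a:P\to P$ sending each coset of $P_a$ to one of its elements, with $\theta_0=\mathrm{id}$ and $\theta_r=1$. Then
$$\mathrm o(f)=f+\sum_{a=1}^r\bigl(\mathrm o(f)\circ\theta_{a-1}-\mathrm o(f)\circ\theta_a\bigr).$$
The $a$-th summand is constant on the cosets of $P_{a-1}$, and by \eqref{small} it has values in $\psi(g_a)R$. By Proposition \ref{bundle}(3) it lies in $\Lambda_R$.

The elements of $R$ whose orbit function lies in $\Lambda_R$ form a closed subring. This subring contains $A'$ and all the variables, so it is $R$. This proves the claim.

By Nakayama's lemma, $\Lambda_R$ has a basis $\mathrm o(f_1),\ldots,\mathrm o(f_h)$. For $f\in R$ there are unique $b_i\in R$ with $\sigma f=\sum_ib_i\,\sigma f_i$ for all $\sigma\in P$. Applying an element of $P$ to these equations and using uniqueness shows that $b_i\in R^P$. Hence $R$ is free over $R^P$, with basis $f_1,\ldots,f_h$.

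It follows that $R^P/\fm'R^P\to R/\fm'R$ is finite and faithfully flat. Its target is regular, so its source is regular. Lifting regular parameters and comparing dimensions, we get
$$R^P=A'[[t_1,\ldots,t_\nu]].$$

\medskip\noindent\textbf{The tame quotient.}
The ring $R/\fm'R$ is the complete local ring of the reduced preimage of the stratum of $y$. The group $G_y$ fixes that stratum, and the fibres of $\bV$ over it, pointwise. So it acts trivially on $R/\fm'R$. Since $G_y/P$ has order prime to $p$, averaging makes the $t_i$ invariant. On $A'$ the group acts through the characters $\chi_m^{1/q}$. Therefore
$$R^{G_y}=\kb[[\tilde x_1^{1/q},\ldots,\tilde x_\ell^{1/q},t_1,\ldots,t_\nu]].$$
This ring is regular, and for $j\le\ell$ the reduced image of $\Delta_j$ is defined by $\tilde x_j^{1/q}$.
\end{proof}

\begin{lemma}\label{descent}
For some $e$, the Frobenius pullback $F^{e*}\cE_0$ is equivariantly isomorphic to $\pi^*\bar\cE_0$ for a vector bundle $\bar\cE_0$ on $\bar X$.
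\end{lemma}
\begin{proof}
Vector bundles on perfect schemes, and their morphisms, satisfy descent for the $v$-topology \cite[Theorem 4.1]{BS}. In particular they descend along the perfections of finite surjective morphisms.

Pass to perfections. The action gives an isomorphism between the two pullbacks of $\cE_0$ to $G\times Y$. Stabilizers act trivially on fibres, so this isomorphism descends along the finite surjection $G\times Y\to Y\times_{\bar X}Y$. The cocycle condition can be checked on points, where it holds. Thus $\cE_0$ descends to the perfection of $\bar X$. The descended bundle and the isomorphism are defined at a finite level.
\end{proof}

\begin{proof}[Proof of the main theorem]
By Chow's lemma and taking a projective closure, we may assume that $X$ is projective. After blowing up $Z$, we may assume that $Z$ is the support of a Cartier divisor.

Apply Theorem \ref{alteration} with the trivial group, and replace the resulting group by its image $G$ in the automorphism group of the alteration. Then apply Proposition \ref{bundle}. The morphism $\bar X=Y/G\to X$ is a purely inseparable alteration, and the preimage of $Z$ is a union of boundary components.

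Let $X'$ have the same topological space as $\bar X$ and the structure sheaf $\cO_{\bar X}\cap k(X)$. It is the normalization in $k(X)$ of a Frobenius image of $\bar X$. So $X'$ is normal and projective, $X'\to X$ is birational, and $\bar X\to X'$ is a finite universal homeomorphism.

Take $n\ge|G|+\dim X$, and take $e$ and $\bar\cE_0$ as in Lemma \ref{descent}. Choose an ample $H$ such that the dual of $\bar\cE=\bar\cE_0\otimes\cO(-p^eqH)$ is globally generated. Put $\bar\bV=\Spec\Sym\bar\cE$. Since $F^{e*}\cE=\pi^*\bar\cE$, the relative Frobenius gives an equivariant finite universal homeomorphism $\bV\to Y\times_{\bar X}\bar\bV$. Hence
$$\widetilde\bV/G\longrightarrow\bar\bV$$
is a finite universal homeomorphism. Let $\bar\bV^\circ$ be the open image of $\widetilde\bV^\circ/G$.

Let $\bA^N_k$ be the space of global sections of $\bar\cE^\vee$. The evaluation map $\bar X\times\bA^N_k\to\bar\bV$ is a surjection of vector bundles over $\bar X$, so it is smooth. Since $\bar X$ is proper, the sections that meet $\bar\bV\setminus\bar\bV^\circ$ form a closed set. Its codimension is at least $n-|G|+1-\dim X$, which is positive and grows with $n$. Let $T$ be its complement, and put
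$$W=(\widetilde\bV^\circ/G)\times_{\bar\bV^\circ}(\bar X\times T).$$
Then $W\to\bar X\times T\to X'\times T$ is a finite universal homeomorphism. Moreover $W$ is smooth over $\widetilde\bV^\circ/G$, so Proposition \ref{smooth} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{AO}]
Apply the Main Theorem to the reduction of $X$ over the perfect closure of $k$. All the data descend to a finite purely inseparable extension $k'$ of $k$. We obtain a smooth $k'$-variety $W$ and a finite universal homeomorphism $W\to X'\times_{k'}T$, where $X'\to X$ is a projective purely inseparable alteration. The generic fibre of $W\to T$ is regular, and the preimage of $Z$ in it has simple normal crossings. This proves (1).

For (2), descend $W$, the preimage of $Z$ with its smooth strata, and the coordinate functions $t_1,\ldots,t_N$ to a finitely generated subfield $k_0\subset k'$. Since $[k':k'^p]=\infty$, the space $\Omega_{k'/k_0}$ has infinite dimension. Choose $a_1,\ldots,a_N\in k'$ with linearly independent differentials in it. After adding suitable $p$-th powers to them, we may assume that $a=(a_i)$ lies in $T$.

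There are $k_0$-derivations $\partial_i$ of $k'$ with $\partial_ia_j=\delta_{ij}$. They extend to $W$ and to each closed stratum, killing all functions defined over $k_0$. Thus $\partial_i(t_j-a_j)=-\delta_{ij}$. So at every point of the fibre $W_a$, the elements $t_j-a_j$ are part of a regular system of parameters, both on $W$ and on each closed stratum. Hence $W_a$ is regular, and the preimage of $Z$ in it has simple normal crossings. Finally $W_a\to X'$ is a finite universal homeomorphism, so $W_a\to X$ is the required alteration.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tight}]
Choose $q$ with $k(W)^q\subset k(X'\times T)$. Let $(R,\fm)$ be a Zariski local ring of $X'$, and let $R(t)$ be the localization of $R[t_1,\ldots,t_N]$ at the extension of $\fm$. The corresponding local ring $S$ of $W$ is regular. By normality, $S^q\subset R(t)\subset S$.

If $x\in I^*$, then $x\in(IS)^*=IS$. Therefore $x^q\in I^{[q]}R(t)\cap R=I^{[q]}$, by faithful flatness.
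\end{proof}

\section{Open Questions}

The conjecture of Abramovich and Oort over a perfect field would follow if one could take $N=0$ in the Main Theorem. Our $N$ depends on the Galois group in Theorem \ref{alteration}. A first step would be to remove this dependence.

\begin{question}
Can $N$ be bounded in terms of $\dim X$ alone?
\end{question}

The variety $W$ is proper over $X\times T$ only. We do not know how to extend it smoothly over the remaining parameters.

\begin{question}
Does $X\times\mathbb P^N$ have a smooth purely inseparable alteration for some $N$?
\end{question}

By Corollary \ref{tight}, we have $\fq^*=\fq^F$ for every parameter ideal on $X'$. To remove the whole of $\fq^*/\fq$ by blowing up, one must also deal with Frobenius closure.

\begin{question}
Does every variety over a perfect field have an $F$-rational projective birational model?
\end{question}

\begin{thebibliography}{99}

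\bibitem{AdJ} D. Abramovich and A.J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. \textbf{6} (1997), 789--801.

\bibitem{AO} D. Abramovich and F. Oort, \emph{Alterations and resolution of singularities}, Progr. Math. \textbf{181}, Birkh\"auser, 2000, 39--108.

\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. \textbf{605} (2013), 93--121.

\bibitem{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017), 329--423.

\bibitem{Bo} J. Borger, \emph{Conductors and the moduli of residual perfection}, Math. Ann. \textbf{329} (2004), 1--30.

\bibitem{BL} S. Bosch and W. L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties I}, Math. Ann. \textbf{270} (1985), 349--379.

\bibitem{Ce} K. \v{C}esnavi\v{c}ius, \emph{Macaulayfication of Noetherian schemes}, Duke Math. J. \textbf{170} (2021), 1419--1455.

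\bibitem{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.

\bibitem{Fa} G. Faltings, \emph{\"Uber Macaulayfizierung}, Math. Ann. \textbf{238} (1978), 175--192.

\bibitem{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem{dJ96} A.J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{dJ97} A.J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997), 599--621.

\bibitem{Kat} K. Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116} (1994), 1073--1099.

\bibitem{Kaw} T. Kawasaki, \emph{On Macaulayfication of Noetherian schemes}, Trans. Amer. Math. Soc. \textbf{352} (2000), 2517--2552.

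\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

\bibitem{Kl} A.A. Klyachko, \emph{Equivariant bundles on toral varieties}, Math. USSR-Izv. \textbf{35} (1990), 337--375.

\bibitem{Kn} F. Knudsen, \emph{The projectivity of the moduli space of stable curves II}, Math. Scand. \textbf{52} (1983), 161--199.

\bibitem{MQ} L. Ma and P.H. Quy, \emph{A Buchsbaum theory for tight closure}, arXiv:2108.02615.

\bibitem{Mac} E. MacBrough, \emph{Normal Macaulayfication}, arXiv:2611.35647.

\bibitem{Q} P.H. Quy, \emph{Tight closure of parameter ideals in local rings $F$-rational on the punctured spectrum}, arXiv:1704.00500.

\bibitem{TO} J. Tate and F. Oort, \emph{Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{3} (1970), 1--21.

\bibitem{Te10} M. Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. \textbf{19} (2010), 603--677.

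\bibitem{Te13} M. Temkin, \emph{Inseparable local uniformization}, J. Algebra \textbf{373} (2013), 65--119.

\bibitem{Te17} M. Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. \textbf{186} (2017), 97--126.

\bibitem{Te17b} M. Temkin, \emph{Metric uniformization of morphisms of Berkovich curves}, Adv. Math. \textbf{317} (2017), 438--472.

\bibitem{To} B. Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. \textbf{67} (1999), 249--281.

\end{thebibliography}
\end{document}
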